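\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rmh}{\mathrm{h}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frd}{\mathfrak{d}}
\DeclareMathOperator{\pol}{pol}

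\begin{document}

\title{Number of integers represented\\ by differences of two powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $m$ and $n$ be coprime, with $2\le m<n$ and $n\ge 11$. The $abc$ Conjecture implies that the integers $ay^m-bx^n$ have density zero. We prove this unconditionally, with a power saving, for infinitely many pairs $(m,n)$, among them all those with $m=n-1$. We deduce that the coefficients of the normalized cusp forms of level one and weights $16$, $22$ and $26$ miss almost all primes, which was previously known under the $abc$ Conjecture. They also miss almost all odd integers.

For the remaining exponents, and for Ramanujan's function $\tau$, we reach the conclusion only after discarding representations of exponential size. The proofs combine a lower bound for linear forms in logarithms with an interpolation determinant involving the fractional part of $x^{1/m}$.
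\end{abstract}

\section{Introduction}\label{S:intro}

Let $a$, $b$ be nonzero integers and let $m,n\ge 2$. For $N\ge 2$, put
$$
\calR(N)=\bigl\{k\in\Z \;\mid\; 0<|k|\le N,\ k=ay^m-bx^n \text{ for some } (x,y)\in\Z^2\bigr\}.
$$
If $d=\gcd(m,n)$ is at least $3$, these integers are values of a binary form of degree $d$, and $\sharp\calR(N)=O(N^{2/d})$ by \cite{Ma,SX}. We are concerned with coprime exponents, and with the question whether $\sharp\calR(N)=o(N)$. This is a density version of Pillai's problem on differences of powers (see \cite{W}). The difficulty is that $x$ is unrestricted: all known upper bounds for $|x|$ are exponential in a power of $|k|$. We have found no unconditional answer in the literature for any coprime pair.

From now on
\begin{equation}\label{Eq:mn}
2\le m<n,\qquad \gcd(m,n)=1,\qquad n\ge 11,
\end{equation}
and we set
$$
\vartheta=\max\Bigl\{\frac{10}{n},\ \frac12+\frac{9}{mn}\Bigr\}\le\frac{10}{11}\cdotp
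$$
Implied constants may depend on $a,b,m,n$ and $\epsilon$. We consider two conditions.

\smallskip
(C1) \emph{For some $q\ge 3$, one of $m$, $n$ is divisible by $q$ and the other by $q-1$.}

(C2) \emph{One of $m$, $n$ is even and the other is divisible by $5$.}
\smallskip

\noindent
Under either of them the answer to the question is positive.

\begin{theorem}[Differences of powers]\label{Th:powers}
Assume \eqref{Eq:mn} and let $\epsilon>0$.\\
(a) Under {\rm (C1)}, we have $\sharp\calR(N)=O(N^{\vartheta+\epsilon})$.\\
(b) Under {\rm (C2)}, we have $\sharp\calR(N)=O(N^{199/200+\epsilon})$.
\end{theorem}

For instance, when $n\ge 11$, almost no integer is of the form $y^{n-1}-x^n$, and almost no integer is the discriminant of a trinomial $T^n+c_1T+c_0\in\Z[T]$.

The same question arises for modular forms. For $\nu\in\{12,16,18,20,22,26\}$, let $\tau_\nu(r)$, $r\ge 1$, be the coefficients of the unique normalized cusp form of weight $\nu$ on $\mathrm{SL}(2,\Z)$, so that $\tau_{12}$ is Ramanujan's $\tau$. Murty, Murty and Shorey \cite{MMS} proved that $\tau$ takes each odd value finitely often. Xiong \cite{X} proved that the primes of the form $|\tau(r)|$ have upper density at most $2/11$ among the primes. Angdinata et al.\ \cite{A} showed that the $abc$ Conjecture implies density zero, and noted that their argument applies to all six forms. We remove the conjecture for three of the six.

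\begin{theorem}[Coefficients of cusp forms]\label{Th:forms}
Let $\epsilon>0$.\\
(a) For $\nu\in\{16,22,26\}$, the number of odd integers in $[-N,N]$ which are values of $\tau_\nu$ is $O(N^{\vartheta_\nu+\epsilon})$, where
$$
\vartheta_{16}=\frac45,\qquad \vartheta_{22}=\frac57,\qquad \vartheta_{26}=\frac{199}{200}\cdotp
$$
In particular, $|\tau_\nu|$ misses almost all primes.\\
(b) For $\nu\in\{12,18,20\}$, the number of primes $\ell\le N$ such that $\ell=|\tau_\nu(r)|$ for some $r\le\exp(N^{4/5})$ is $O(N^{107/110+\epsilon})$.
\end{theorem}

\begin{remark}
We are not able to remove the restriction on $r$ in (b). The problem therefore remains open for $\tau$ itself, as it does for the pair $(m,n)=(2,11)$. Section \ref{S:conj} states what is missing.
\end{remark}

Both theorems rest on an estimate which holds for all pairs \eqref{Eq:mn}. Let $\calR(N,\Lambda)$ be the set of $k\in\calR(N)$ having a representation with $|x|\le\rme^\Lambda$.

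\begin{theorem}\label{Th:main}
Assume \eqref{Eq:mn} and let $\epsilon>0$. Uniformly for $N\ge2$ and $\Lambda\ge1$,
$$
\sharp\calR(N,\Lambda)=O\bigl(N^{\vartheta+\epsilon}+N^{6/(mn)+\epsilon}\Lambda^{7/8}\bigr).
$$
\end{theorem}

Since this bound involves a power of $\log|x|$ rather than of $|x|$, it can be combined with linear forms in logarithms. The new ingredient in its proof is a third integer variable, $u=\lfloor x^{1/m}\rfloor$. There are many polynomials in $x,y,u$, of arbitrarily large degree, whose size involves only a bounded power of $x$ (\S\ref{S:poly}). A determinant formed with their values is small when the fractional parts of the numbers $x^{1/m}$ are close to each other, even though the values of $k$ are different (\S\ref{S:det}).

The general scheme is that of the determinants of Bombieri and Pila \cite{BP} and of Laurent \cite{La}. Our second zero estimate follows the method of Philippon \cite{Ph} and Faltings \cite{Fa}. Rational approximations to $\sqrt x$ were used for small values of $|x^3-y^2|$, in a different way, by Elkies \cite{El}. The bound for $x$ in \S\ref{S:size} adapts the argument of Pasten \cite{Pa} for Mordell's equation, which builds on Okazaki \cite{Ok}.

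It suffices to prove Theorems \ref{Th:powers} and \ref{Th:main} for $a=b=1$. Indeed, by the Chinese remainder theorem there is an integer $c=a^ib^j$ such that $ca$ is an $m$--th power and $cb$ is an $n$--th power, and we may replace $k$ by $ck$. The letters $a$ and $b$ are then free for other uses.

\section{Polynomials with a pole of small order}\label{S:poly}

Put $w=mn$ and $g=(m-1)(n-1)/2$. The semigroup $\calS$ generated by $m$ and $n$, with $0$ included, contains every integer $\ge 2g$ and does not contain $1$. We give $x,y,u$ the weights $m,n,1$ and write $k=y^m-x^n$. For $i\in\calS$, let $f_i$ be the unique monomial $x^ay^b$ of weight $i$ with $b<m$. The products $k^lf_i$, with $l\in\Z$ and $i\in\calS$, form a basis of $\C[x,y,k^{-1}]$.

The substitution
\begin{equation}\label{Eq:subst}
x=(\kappa/z)^m,\qquad y=(\kappa/z)^n(1+z^w)^{1/m},\qquad u=\kappa/z+\beta
\end{equation}
gives $k=\kappa^w$. It sends $G\in\C[x,y,u,k^{-1}]$ to a Laurent series $\widehat G$ in $z$ with coefficients in $\C[\beta,\kappa^{\pm1}]$, convergent for $0<|z|<1$. If $G$ is homogeneous of weight $d$, then $\widehat G$ is homogeneous of degree $d$ in $(\beta,\kappa)$.

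Let $\pol G$ be the order of the pole of $\widehat G$ at $z=0$. It is additive on products. Since
\begin{equation}\label{Eq:lead}
\widehat{k^lf_i}=\kappa^{wl+i}z^{-i}\bigl(1+O(z)\bigr),
\end{equation}
we have $\pol G\in\calS$ when $G\ne0$ does not involve $u$. In general, the leading coefficient of $\widehat G$ in $\beta$ is the image of the leading coefficient of $G$ in $u$. Hence $\pol G\ge0$ for every $G\neq0$.

\begin{definition}
For integers $D\ge\Delta\ge4g$, let $W(D,\Delta)$ be the space of $G\in\C[x,y,u,k^{-1}]$ such that $z^\Delta\widehat G$ is a power series in $z$ whose coefficients are polynomials in $(\beta,\kappa)$ of total degree $\le D$. Let
$$
\calI=\bigl\{(\sigma,b,i)\in\Z_{\ge0}^2\times\calS\;\mid\;\sigma+b\le D,\ i\le\Delta,\ b\equiv i \bmod w\bigr\}.
$$
A family of elements of $W(D,\Delta)$ indexed by $\calI$ is \emph{triangular} if the element of index $(\sigma,b,i)$ is equal to $k^{(b-i)/w}f_iu^\sigma$ plus terms of lower degree in $u$.
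\end{definition}

By \eqref{Eq:lead}, if $G\in W(D,\Delta)$ has degree $\sigma$ in $u$, its leading coefficient is a linear combination of the $k^{(b-i)/w}f_i$ with $(\sigma,b,i)\in\calI$. So a triangular family is a basis of $W(D,\Delta)$, and \emph{the transition matrix between two triangular families has determinant $1$}. We construct one such family with small denominators and another with small values.

\begin{lemma}\label{L:integral}
There is a triangular family whose elements $G$ are homogeneous and satisfy $m^Dk^{\lfloor\Delta/w\rfloor}G\in\Z[x,y,u]$.
\end{lemma}

\begin{proof}
Put $\xi=\kappa/z$ and $k'=k/m^2$, so that $z^w=m^2k'\xi^{-w}$. The series $(1+m^2T)^{1/m}$ has integer coefficients. Hence the image of a homogeneous element of weight $d$ of $\Z[x,y,u,k']$ is a sum of terms
$$
c\,\beta^ak'^{\,l}\xi^j,\qquad c\in\Z,\quad a,l\ge0,\quad a+wl+j=d .
$$
When $j\ge2g$, such a term is removed by subtracting $ck'^{\,l}f_ju^a$. The only other terms affected have a smaller $a$, or the same $a$ and a smaller $j$.

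Start from $f_iu^\sigma$ and remove, in decreasing lexicographic order of $(a,j)$, all terms with $a<\sigma$ and $j\ge 2g$. After finitely many steps we obtain an element of $\Z[x,y,u,k']$ of weight $\sigma+i$, with leading term $f_iu^\sigma$ and with a pole of order at most $\max\{i,2g\}\le\Delta$. Multiply it by $k^{(b-i)/w}$. The image of the product is homogeneous of degree $\sigma+b$ in $(\beta,\kappa)$ and has degree $\sigma$ in $\beta$, so the product lies in $W(D,\Delta)$. The assertion on denominators follows from $2(\sigma+i)/w\le D$ and $(b-i)/w\ge-\lfloor\Delta/w\rfloor$.
\end{proof}

Let $\calC^0$ be the smooth affine curve $Y^m=X^n+1$. Its smooth completion $\calC$ has genus $g\ge1$ and a single point $\infty$ at infinity. A local parameter $z$ at $\infty$ is given by $X=z^{-m}$, $Y=z^{-n}(1+z^w)^{1/m}$.

\begin{lemma}\label{L:small}
There are a constant $c_\Delta$, independent of $D$, and a triangular family whose element $G$ of index $(\sigma,b,i)$ satisfies
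$$
|z^\Delta\widehat G|\le c_\Delta^D\,S^\sigma H^{\sigma+b}
$$
whenever $S\ge\sqrt D$, $H>0$, $|z|\le1/2$, $|\kappa|=H$ and $|\beta|\le2SH$.
\end{lemma}

\begin{proof}
We use the classical Baker--Akhiezer functions (see \cite{Du}). Fix a symplectic basis of $H_1(\calC,\Z)$. Let $J$ be the Abel map and $\Theta$ the Riemann theta function. Let $\Omega$ be the differential with zero $a$--periods which is holomorphic on $\calC^0$ and has principal part $\mathrm{d}(1/z)$ at $\infty$. Write its vector of $b$--periods as $2\pi\sqrt{-1}\,V$.

Let $\mathcal D$ be a non-special effective divisor of degree $g$ on $\calC^0$. By Riemann's theorem, it is the divisor of zeros of $\Theta(J(Q)+v)$ for some $v\in\C^g$. For $f\in H^0(\Delta\infty-\mathcal D)$, the function
$$
\psi(Q,\lambda)=f(Q)\,\exp\Bigl(-\lambda\int^Q\Omega\Bigr)\,
\frac{\Theta(J(Q)+v-\lambda V)}{\Theta(J(Q)+v)}
$$
is single valued, and it has the following properties.
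\begin{itemize}
\item It is holomorphic on $\calC^0\times\C$, and $\psi(Q,0)=f(Q)$.
\item The function $\chi(z,\lambda)=z^\Delta\rme^{\lambda/z}\psi$ is holomorphic for $|z|<1$, $\lambda\in\C$. It satisfies $|\chi|\le c\exp(c|\lambda|^2)$ for $|z|\le1/2$, with $c$ depending on $f$.
\end{itemize}
The last bound is the usual growth estimate for $\Theta$.

Choose two such divisors $\mathcal D$, $\mathcal D'$ with disjoint supports. As $\Delta\ge4g$, the Riemann--Roch theorem gives
$$
H^0(\Delta\infty)=H^0(\Delta\infty-\mathcal D)+H^0(\Delta\infty-\mathcal D').
$$
By linearity, a function $\psi$ with the two properties exists for each $f=f_i(X,Y)$ with $i\le\Delta$.

Let $U$ be a variable and put
$$
\Gamma=\frac{\partial^\sigma}{\partial\lambda^\sigma}\bigl(\rme^{\lambda U}\psi\bigr)\Big|_{\lambda=0}
=z^{-\Delta}\frac{\partial^\sigma}{\partial\lambda^\sigma}\bigl(\rme^{\lambda(U-1/z)}\chi\bigr)\Big|_{\lambda=0}.
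$$
This is a polynomial in $U$ with leading term $f_iU^\sigma$. Its coefficients are holomorphic on $\calC^0$ and meromorphic at $\infty$, so they are polynomials in $X,Y$. If $\sigma\geq 1$, apply Cauchy's inequality on the circle $|\lambda|=\sigma/S$, whose radius is at most $\sqrt\sigma$. This gives
\begin{equation}\label{Eq:Gamma}
|z^\Delta\Gamma|\le\sigma!\,(S/\sigma)^\sigma\rme^{2\sigma}\,c\,\rme^{c\sigma}\le c_\Delta^DS^\sigma
\qquad\bigl(|z|\le\tfrac12,\ |U-1/z|\le2S\bigr).
\end{equation}
The final bound is clear for $\sigma=0$.

Replace $\Gamma$ by the mean of $\zeta^{-\sigma-i}\Gamma(\zeta^mX,\zeta^nY,\zeta U)$ over the $w$--th roots of unity $\zeta$. These substitutions send $z$ to $z/\zeta$. Thus the leading term, the bound $\Delta$ for the poles of the coefficients of $\Gamma$ in $U-1/z$, and \eqref{Eq:Gamma} are all preserved. Every monomial of $\Gamma$ now has weight congruent to $\sigma+b$ modulo $w$. Therefore
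$$
G=\kappa^{\sigma+b}\,\Gamma(x/\kappa^m,\,y/\kappa^n,\,u/\kappa)
$$
lies in $\C[x,y,u,k^{-1}]$. It has the required properties, since $U-1/z=\beta/\kappa$.
\end{proof}

We shall use the two derivations
$$
\partial=\frac{\partial}{\partial u},\qquad
E=mx\frac{\partial}{\partial x}+ny\frac{\partial}{\partial y}+u\frac{\partial}{\partial u}\cdotp
$$
Under \eqref{Eq:subst} they become $\partial/\partial\beta$ and $\beta\,\partial/\partial\beta+\kappa\,\partial/\partial\kappa$. They preserve $W(D,\Delta)$, and $\partial E-E\partial=\partial$.

\section{An interpolation determinant}\label{S:det}

Put $H=N^{1/w}$. By a \emph{point} we mean a triple $P=(x,y,u)$ of positive integers with $0<|y^m-x^n|\le N$ and $u=\lfloor x^{1/m}\rfloor$. We attach to it the integer $k=y^m-x^n$, a complex root $\kappa=k^{1/w}$, and the numbers
$$
\beta=u-x^{1/m},\qquad z=\kappa/x^{1/m},\qquad \ell(P)=\log\frac1{2|z|}\cdotp
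$$
When $\ell(P)\ge0$, the relations \eqref{Eq:subst} hold.

Fix $0<\eta<1$. For $0<\rho\le1$ and $L\ge1$, a \emph{$(\rho,L)$--cluster} is a set of points which satisfy, for some common $\beta_0\in[-1,0]$,
$$
|\beta-\beta_0|\le\rho,\qquad L\le\ell(P)\le(1+\eta)L.
$$
The values of $k$ in a cluster need not be close to each other.

\begin{proposition}\label{P:det}
Let $D\ge\Delta\ge4g/\eta$ and $S\ge\sqrt D$, and let $N$ be large in terms of $\eta$ and $\Delta$. Put
$$
M=\dim W(D,\Delta),\qquad\omega=\log(SH/\rho),\qquad R=\frac{\Delta L}{\omega D},
$$
and assume $1/50\le R\le1$. Let $P_1,\dots,P_M$ be points of a $(\rho,L)$--cluster, not necessarily distinct. Suppose that the $M$ linear forms $G\mapsto(\partial^{t_j}E^{e_j}G)(P_j)$ are linearly independent on $W(D,\Delta)$, and let $\bar t$ be the mean of the $t_j+e_j$. Then, for $1/5\le\theta\le2/5$,
\begin{equation}\label{Eq:key}
\theta\le\frac{\theta^3(4-\theta)}{12R}+R+\frac{\log(SH^2)}{3\omega}
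+\frac{\Delta\log H+\bar t\log(2D/\rho)}{\omega D}+O(\eta),
\end{equation}
where the implied constant depends only on $m$ and $n$.
\end{proposition}

\begin{proof}
Let $\delta\ne0$ be the determinant of the values of these linear forms (columns) on a triangular family (rows). It does not depend on the family. The derivation $E$ multiplies a homogeneous element by its weight, so Lemma \ref{L:integral} yields
\begin{equation}\label{Eq:lower}
|\delta|\ge(m^DH^\Delta)^{-M}.
\end{equation}

For the upper bound take the family of Lemma \ref{L:small}, and expand
$$
z^\Delta\widehat G=\sum_{s=(s_1,s_2,s_3)}c_s(G)
\Bigl(\frac{\beta-\beta_0}{SH}\Bigr)^{s_1}\Bigl(\frac\kappa H\Bigr)^{s_2}(2z)^{s_3}.
$$
Cauchy's inequality gives $|c_s(G)|\le c_\Delta^DS^\sigma H^{\sigma+b}$. The series $\widehat G$ is invariant under $(\kappa,z)\mapsto(\zeta\kappa,\zeta z)$ when $\zeta^w=1$. So $s$ may be restricted to
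\begin{equation}\label{Eq:slots}
s\in\Z_{\ge0}^3,\qquad s_1+s_2\le D,\qquad s_2+s_3\equiv\Delta\bmod w .
\end{equation}

Give the polynomials $\sum c_{a,b}(\beta-\beta_0)^a\kappa^b$ of degree $\le D$ the norm $\sum|c_{a,b}|\rho^aH^b$. Both $\partial$ and $E$ have operator norm at most $2D/\rho$. Hence the $j$--th linear form, applied to $z^{-\Delta}$ times the monomial of index $s$, has absolute value at most
$$
2^\Delta\rme^{(1+\eta)\Delta L}(2D/\rho)^{t_j+e_j}\,\rme^{-v(s)},\qquad v(s)=s_1\omega+s_3L .
$$
On $\calI$, the means of $\sigma$ and $\sigma+b$ are $D/3+O(1)$ and $2D/3+O(1)$. Moreover
$$
M=\bigl(1+O(\eta)\bigr)\frac{\Delta D^2}{2w}\cdotp
$$
We expand $\delta$ by the Cauchy--Binet formula and bound each minor trivially. This gives
\begin{multline}\label{Eq:upper}
\frac{\log|\delta|}M\le\frac D3\log(SH^2)+(1+\eta)\Delta L+\bar t\log(2D/\rho)\\
+\frac{\log\Sigma}M+O(\omega)+O_\Delta(D),
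\end{multline}
where $\Sigma$ is the sum of $\exp\bigl(-\sum_{s\in\mathcal J}v(s)\bigr)$ over all sets $\mathcal J$ of $M$ distinct indices \eqref{Eq:slots}.

Put $v_0=\theta\omega D$ and $\Xi=\sum_s(v_0-v(s))_+$, where $t_+=\max\{t,0\}$. From the identity $v=\max\{v,v_0\}-(v_0-v)_+$ we obtain
$$
\Sigma\le\rme^{\Xi}\Bigl(\sum_s\rme^{-\max\{v(s),v_0\}}\Bigr)^M
\le\rme^{\Xi}\Bigl((D+1)^2\Bigl(\frac{v_0}L+3\Bigr)\rme^{-v_0}\Bigr)^M .
$$
Since $v_0/L=\theta\Delta/R\le20\Delta$, it follows that
\begin{equation}\label{Eq:Sigma}
\frac{\log\Sigma}M\le\frac\Xi M-v_0+O(\log D).
\end{equation}
For given $s_1$ and $s_3$ there are $(D-s_1)/w+O(1)$ values of $s_2$. Thus $\Xi$ is a Riemann sum with relative meshes $\omega/v_0$ and $L/v_0$, which are both $O(\eta)$. We find
\begin{align*}
\Xi&=\bigl(1+O(\eta)\bigr)\int_0^\infty\!\!\int_0^\infty\frac{D-s_1}w\,(v_0-s_1\omega-s_3L)_+\,\mathrm ds_1\,\mathrm ds_3\\
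&=\bigl(1+O(\eta)\bigr)\frac{Dv_0^3}{6w\omega L}\Bigl(1-\frac\theta4\Bigr),
\end{align*}
and therefore
$$
\frac\Xi M=\Bigl(\frac{\theta^3(4-\theta)}{12R}+O(\eta)\Bigr)\omega D.
$$
Now combine \eqref{Eq:lower}, \eqref{Eq:upper} and \eqref{Eq:Sigma}, and divide by $\omega D$. The remaining errors are $O(1/D)+O_\Delta(1/\omega)$. They are $O(\eta)$ for large $N$, because $\omega\ge\log H$.
\end{proof}

\section{Two zero estimates}\label{S:zero}

The first estimate will serve when $x$ is bounded by a power of $N$.

\begin{lemma}\label{L:zero1}
Let $G\in W(D,\Delta)$ be nonzero. There is a plane curve of degree $O(D^2)$ which contains $(x,y)$ for every point $P=(x,y,u)$ such that $\partial^tG(P)=0$ for $0\le t\le\Delta$.
\end{lemma}

\begin{proof}
Let $F=F_au^a+F_{a-1}u^{a-1}+\cdots\in\C[x,y,u]$ have degree $a\ge1$ in $u$. We claim that $\pol F\ge1$. Otherwise $\pol F_a=0$, and the coefficient $a\widehat F_a\kappa/z+\widehat F_{a-1}$ of $\beta^{a-1}$ has no pole. This forces $\pol F_{a-1}=1$, whereas $1\notin\calS$.

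The polynomial $k^\Delta G$ has degree $O(D)$. Factor it as $G_0(x,y)\prod G_j^{\mu_j}$, where the $G_j$ are irreducible and involve $u$. By the claim, $\sum\mu_j\le\pol G\le\Delta$. Outside the curve
$$
G_0\prod_j\operatorname{Res}_u(G_j,\partial G_j)=0,
$$
each $G_j(x,y,\cdot)$ is a nonzero polynomial with simple roots. There, the roots of $G(x,y,\cdot)$ have multiplicity at most $\Delta$.
\end{proof}

In the second estimate $D$ may be arbitrarily large compared with $\Delta$.

\begin{lemma}\label{L:zero2}
Let $G\in W(D,\Delta)$ be nonzero, and let $T\le D$ be a positive integer with $T^2>6\Delta D$. Consider a set of points at which $\partial^tE^eG$ vanishes for $t+e\le3T$. Suppose that the values of $k$ at these points are distinct, and that so are the values of $x^n/k$. Then the set has at most $42\Delta D^2/T^2$ elements.
\end{lemma}

\begin{proof}
\emph{A projective threefold.} Put $x=\kappa^mX$ and $y=\kappa^nY$. Then $G$ becomes a function on $\calU=\calC^0\times\C^\times\times\C$, with coordinates $(X,Y,\kappa,u)$. Our points lift to $\calU$. They lie over distinct points of $\calC$, since $X^n=x^n/k$, and they have distinct coordinates $\kappa$. The vector fields $\partial$ and $E=\kappa\,\partial/\partial\kappa+u\,\partial/\partial u$ span the tangent spaces to the fibres of $\calU\to\calC^0$.

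Let $\phi=X^aY^b$ with $a,b\in\Z$ and $ma+nb=1$, so that $\phi-1/z$ is holomorphic at $\infty$. Let $\mathcal E$ be the vector bundle on $\calC$ with frame $(1,\kappa,u)$ over $\calC^0$ and frame $(1,\kappa,u-\phi\kappa)$ at $\infty$. Then $\calP=\operatorname{Proj}\operatorname{Sym}\mathcal E$ is a smooth projective threefold containing $\calU$. Let $\frh$ be its tautological class and $\frf$ the class of a fibre.

The bundle $\mathcal E$ is an extension of trivial bundles. Hence $\frh$ is nef and $\frh^3=0$, while $\frh^2\frf=1$ and $\frf^2=0$. The elements of $W(D,\Delta)$ are sections of the nef line bundle $\calL=\mathcal O_{\calP}(D)\otimes\mathcal O_{\calC}(\Delta\infty)$. Its class is $D\frh+\Delta\frf$, and $\calL^3=3\Delta D^2$.

We claim that
\begin{equation}\label{Eq:curves}
\frh\cdot Z\ge1\quad\text{for every irreducible curve $Z\subset\calP$ meeting $\calU$.}
\end{equation}
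Otherwise $Z$ is disjoint from the divisor of the section $1$. Then $Z$ is not contained in a fibre, and $\kappa$ is regular on $Z$, hence equal to a nonzero constant. The function $u/\kappa$ on $Z$ is regular over $\calC^0$, and $u/\kappa-\phi$ is regular over $\infty$. Its trace is a function on $\calC$ whose only pole is simple. This is impossible since $g\ge1$.

\smallskip
\emph{A B\'ezout inequality.} For $0\le s\le3$, let $V_s$ be the span of the $\partial^tE^eG$ with $t+e\le sT$, and let $B_s\subset\calP$ be its base scheme. At each of our points, the four local dimensions of the $B_s$ form a non-increasing sequence in $\{0,1,2\}$. So the point lies on a common irreducible component $Z$ of $B_s$ and $B_{s+1}$, for some $s\le2$.

Fix $s$, and let $\mu_Z$ be the length of $B_s$ at the generic point of $Z$. For each codimension $c$, the sum over the components of that codimension satisfies
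\begin{equation}\label{Eq:Bezout}
\sum_{\operatorname{codim}Z=c}\mu_Z\,(\calL^{3-c}\cdot Z)\le3\Delta D^2 .
\end{equation}
To see this, intersect $\calP$ successively with $c$ general members of $V_s$. Before each step, discard the components which lie in $B_s$. Since $\calL$ is nef, the resulting cycle has $\calL$--degree at most $\calL^3$. No discarded component contains a component $Z$ of $B_s$ of codimension $c$. So $Z$ occurs in the cycle with the length of a local complete intersection containing $B_s$, which is at least $\mu_Z$.

\smallskip
\emph{The possible components.} Let $Z$ be a common component of $B_s$ and $B_{s+1}$ meeting $\calU$. The members of $V_s$ vanish to order $>T$ along the fibres at every point of $Z\cap\calU$. Restricting them to the fibre which contains $Z$, or to a general fibre if $Z$ dominates $\calC$, we obtain the lower bounds for $\mu_Z$ in the following table. The last column follows from \eqref{Eq:Bezout}.
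$$
\begin{array}{l|c|c|c}
Z&\mu_Z\ge&\calL\text{--degree}\ge&\text{number}\le\\ \hline
\text{point}&T^2/2&1&6\Delta D^2/T^2\\
\text{curve in a fibre}&T&D&3\Delta D/T\\
\text{fibre}&1&D^2&3\Delta\\
\text{surface }\kappa=\text{constant}&T&2\Delta D&3D/(2T)\\
\text{other curve}&T^2/2&D&6\Delta D/T^2\\
\text{other surface}&T&D^2&3\Delta/T
\end{array}
$$
The degrees in the last two lines come from \eqref{Eq:curves}. For a surface on which $\kappa$ is not constant, we first intersect it with a suitable divisor $\kappa=\text{constant}$, of class $\frh$, and get $\frh^2\cdot Z\ge1$.

Our hypotheses give $T^2>6\Delta D$ and $T>6\Delta$, so the last two types do not occur. A component of one of the first four types contains at most one of our points. There are at most $14\Delta D^2/T^2$ such components for each of the three values of $s$.
\end{proof}

\section{On the integers with a representation of bounded size}\label{S:count}

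We need the following case of a theorem of Heath-Brown \cite[Theorem 15]{HB}. \emph{Let $F\in\Z[X_1,X_2]$ be absolutely irreducible of degree $d$, with coefficients bounded by $\|F\|$. Let $B_1,B_2\ge2$, and let $B$ be the largest value of $B_1^{e_1}B_2^{e_2}$ over the monomials $X_1^{e_1}X_2^{e_2}$ of $F$. Then the number of integer zeros of $F$ with $|X_1|\le B_1$ and $|X_2|\le B_2$ is}
\begin{equation}\label{Eq:HB}
O_{d,\epsilon}\Bigl(B^\epsilon\exp\Bigl(\frac{\log B_1\log B_2}{\log B}\Bigr)\log(2\|F\|)\Bigr).
\end{equation}

\begin{lemma}\label{L:curve}
Let $A\ge1$. At the integer points with $|x|,|y|\le N^A$ of a complex plane curve of degree $\le A$, the polynomial $k=y^m-x^n$ takes $O_{A,\epsilon}(N^{1/2+\epsilon})$ values in $[-N,N]$.
\end{lemma}

\begin{proof}
We may assume that the curve is irreducible and that $k$ is not constant on it. For $v\in\{x,y\}$, the functions $k$ and $v$ satisfy an irreducible equation $F_v(k,v)=0$ of bounded degree, which involves $v$. We may also assume that more than $(\deg F_v)^2$ values are taken. By B\'ezout's theorem, $F_v$ is then determined up to a scalar by its vanishing at the corresponding integer points. So it can be chosen with integer coefficients of size $N^{O(1)}$.

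If $F_v$ has degree $\ge2$ in $v$, apply \eqref{Eq:HB} with $B_1=N$, $B_2=N^A$ and $B\ge N^{2A}$. If $F_v=F_1(k)v-F_0(k)$ with $F_1$ not constant, then $F_1(k)$ divides the nonzero resultant of $F_0$ and $F_1$. This leaves $O(N^\epsilon)$ values of $k$.

In the remaining case $x$ and $y$ are polynomials in $k$, with $y^m-x^n=k$ identically. They are coprime and not constant, and $m\deg y=n\deg x=e$, say. The Mason--Stothers inequality gives $e\le e/m+e/n$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main}]
We may assume that $N$ is large and that $\Lambda\le N^2$, since otherwise the bound is trivial.

\smallskip
\emph{Small values of $x$.} The number of $y$ with $|y^m-x^n|\le N$ is $O(N^{1/m})$ when $|x|^n\le2N$, and $O(1+N|x|^{-n+n/m})$ otherwise. So the representations with $|x|\le2^mN^{10/n}$ give
$$
O\bigl(N^{1/m+1/n}+N^{10/n}\bigr)=O(N^\vartheta)
$$
values of $k$.

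For larger $|x|$, the integers $y^m$ and $x^n$ have the same sign. Changing $k$ into $-k$ if necessary, we may suppose $x,y>0$. We choose one point $P$ for each remaining $k$. It satisfies $9\log H\le\ell(P)\le\Lambda$.

Let $\eta>0$ be small enough in terms of $m$ and $n$, and put
$$
\Delta_0=\lceil4g/\eta\rceil,\qquad A=4/\eta^2.
$$

\smallskip
\emph{The points with $\ell(P)\le A\log N$.} Put $\rho=H^{-9}$. These points fall into $O(H^9)$ clusters, with $9\log H\le L\le A\log N$. Fix one cluster and take
$$
D=\lceil5Aw\Delta_0\rceil,\qquad S=\sqrt D,\qquad
\Delta=\Bigl\lfloor\frac{2D\log H}{5L}\Bigr\rfloor .
$$
Then $\Delta_0\le\Delta\le2D/45$, $\omega=10\log H+O_\eta(1)$ and $R=1/25+O(\eta)$.

We claim that the pairs $(x,y)$ of the cluster lie on one of the curves of degree $O(D^2)$ given by Lemma \ref{L:zero1}. Suppose not. Then, for each $\Delta'$ with $4g\le\Delta'\le\Delta$, the linear forms $G\mapsto\partial^tG(P)$ with $t\le\Delta'$ and $P$ in the cluster have no common nonzero root in $W(D,\Delta')$. Their rank on $W(D,\Delta)$ is therefore at least $\dim W(D,\Delta')$.

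Choose a basis of the dual of $W(D,\Delta)$ among these forms, taking at each step the least possible $t$. The $j$--th smallest order $t$ is then at most the $j$--th smallest of the numbers $\max\{i,4g\}$, for $(\sigma,b,i)\in\calI$. Each $i$ occurs $D^2/(2w)+O(D)$ times in $\calI$, so $\bar t\le\Delta/2+O(1)$. Now \eqref{Eq:key} with $\theta=1/5$ gives
$$
\frac15\le\frac{19}{300}+\frac1{25}+\frac1{15}+\frac{11}{450}+O(\eta)=\frac7{36}+O(\eta),
$$
which is false for small $\eta$. The claim follows.

In this range $x$ and $y$ are $N^{O(1)}$. By Lemma \ref{L:curve}, the number of these points is $O(H^9N^{1/2+\epsilon})=O(N^{\vartheta+\epsilon})$.

\smallskip
\emph{The points with $\ell(P)>A\log N$.} Put $S=\sqrt\Lambda$ and $\rho=\Lambda^{-7/8}H^{-5}$. Then
$$
\omega=\frac{11}4\log S+6\log H\le4\log N,\qquad\frac{\log(SH^2)}{3\omega}\le\frac4{33}\cdotp
$$
The points fall into $O(\rho^{-1}\log N)$ clusters, with $A\log N\le L\le\Lambda$. Fix one cluster and take
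$$
\Delta=\Delta_0,\qquad D=\lceil7\Delta L/\omega\rceil,\qquad T=\lceil\eta D\rceil .
$$
We have $D\ge7\Delta/\eta^2$, whence $T^2>6\Delta D$ and $R=1/7+O(\eta)$. For large $N$ we also have $D\le L\le S^2$ and $\log(2D/\rho)\le2\omega$.

Consider the linear forms $G\mapsto\partial^tE^eG(P)$ with $t+e\le3T$ and $P$ in the cluster. If they spanned the dual of $W(D,\Delta)$, then \eqref{Eq:key} with $\theta=2/5$ and $\bar t\le3T$ would give
$$
\frac25\le\frac{84}{625}+\frac17+\frac4{33}+O(\eta)\le0.3985+O(\eta),
$$
which is false for small $\eta$. So they all vanish at some $G\ne0$. By Lemma \ref{L:zero2}, the ratio $x^n/k$ takes at most $42\Delta_0/\eta^2$ values on the cluster.

Two points with the same ratio satisfy $(x',y',k')=(c^mx,c^ny,c^wk)$ for some rational $c>0$. Hence each value of the ratio accounts for at most $N^{1/w}=H$ points. The number of points in this range is therefore
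$$
O(H\rho^{-1}\log N)=O\bigl(N^{6/w}\Lambda^{7/8}\log N\bigr).\qedhere
$$
\end{proof}

\section{A bound for the size of the solutions}\label{S:size}

We write $\rmh$ for the absolute logarithmic height. The following statement is a standard consequence of the theorem of Baker and W\"ustholz \cite{BW}.

\begin{proposition}\label{P:Baker}
Let $\gamma_1,\dots,\gamma_s\in\C^\times$ lie in a number field of degree $\le d$, and let $b_1,\dots,b_s$ be integers with $|b_j|\le B$, where $B\ge2$. If $\gamma=\gamma_1^{b_1}\cdots\gamma_s^{b_s}\ne1$, then
$$
\log|\gamma-1|\ge-c(s,d)\,(\log B)\prod_{j=1}^s\max\{1,\rmh(\gamma_j)\}.
$$
\end{proposition}

The next lemma is the device of Okazaki and Pasten \cite{Ok,Pa} by which the regulator enters only once.

\begin{lemma}\label{L:generators}
Let $K$ be a number field of degree $\le q$ with regulator $R_K$, and let $\gamma\ne0$ be an integer of $K$. Then $\gamma=\zeta\gamma_1^{b_1}\cdots\gamma_s^{b_s}$, where $\zeta\in K$ is a root of unity, $s\le q$, $\gamma_j\in K^\times$, $|b_j|\ll_q\rmh(\gamma)$ and
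$$
\prod_{j=1}^s\max\{1,\rmh(\gamma_j)\}\ll_q R_K\log\bigl(2|\mathrm N_{K/\Q}\gamma|\bigr).
$$
\end{lemma}

\begin{proof}
The logarithmic embedding at the archimedean places maps the group generated by $\gamma$ and the units onto a lattice of covolume $\ll R_K\log(2|\mathrm N_{K/\Q}\gamma|)$. Its kernel consists of roots of unity. Each element of the group is an integer or the inverse of an integer, so its height is comparable with the length of its image. Nonzero vectors have length $\gg1$ by Northcott's theorem.

Take for the $\gamma_j$ lifts of a reduced basis. The product of the lengths of the basis vectors is $\ll$ the covolume. By Cramer's rule, $|b_j|\,\rmh(\gamma_j)\ll\rmh(\gamma)$.
\end{proof}

\begin{proposition}\label{P:size}
Let $q\ge3$ and $\epsilon>0$, and let $x,y$ be positive integers.\\
(a) If $k=y^{q-1}-x^q\ne0$, then $\log x\ll_{q,\epsilon}|k|^{1/2+\epsilon}$.\\
(b) If $q$ is odd and $k=y^2-x^q\ne0$, then $\log x\ll_{q,\epsilon}|k|^{(q-1)/4+\epsilon}$.
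\end{proposition}

The case $q=3$ is due to Pasten \cite[Theorem 1.1]{Pa}.

\begin{proof}
We attach to $(x,y)$ a monic polynomial $f\in\Z[T]$ of degree $q$, and write $\frd$ for the absolute value of its discriminant. In case (a), take
$$
f=T^q-qxT+(q-1)y,\qquad\frd=q^q(q-1)^{q-1}|k|,
$$
and put $\xi=x^{1/(q-1)}$, $f_0=T^q-qT+q-1$, $t_0=1$.

In case (b), let $D_q$ be the Dickson polynomial, defined by $D_q(t+x/t,x)=t^q+(x/t)^q$. Its critical values are $\pm2x^{q/2}$, each taken $(q-1)/2$ times. Take
$$
f=D_q(T,x)-2y,\qquad\frd=q^q|4k|^{(q-1)/2},
$$
and put $\xi=x^{1/2}$, $f_0=D_q(T,1)-2$, $t_0=2\cos(2\pi/q)$.

In both cases $t_0$ is a root of $f_0$ of multiplicity exactly two, and $f_0'''(t_0)\ne0$. In case (b) the last fact follows from Chebyshev's differential equation, which gives $(t_0^2-4)f_0'''(t_0)=-3t_0f_0''(t_0)$.

We may assume that $x$ is large and that $x\ge|k|$. Then $\xi^{-q}f(\xi T)=f_0(T)+c$ with $0<|c|\ll|k|x^{-q}\le x^{-2}$. So $f$ has two distinct roots $\alpha_1,\alpha_2$ with $\alpha_j/\xi=t_0+O(1/x)$. Writing $f=(T-\alpha_1)(T-\alpha_2)F$, we find
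$$
\gamma:=-\frac{f'(\alpha_1)}{f'(\alpha_2)}=\frac{F(\alpha_1)}{F(\alpha_2)}
=1+\Bigl(\frac{f_0'''(t_0)}{3f_0''(t_0)}+o(1)\Bigr)\frac{\alpha_1-\alpha_2}\xi\cdotp
$$
Thus $0<|\gamma-1|\ll1/x$.

Let $K_j=\Q(\alpha_j)$. The integer $f'(\alpha_j)$ has height $\ll\log x$, and its norm divides $\frd$. We apply Lemma \ref{L:generators} together with Landau's bound $R_K\ll|\operatorname{disc}K|^{1/2+\epsilon}$. There are two cases.

If $\alpha_1$ and $\alpha_2$ are conjugate, let $\iota:K_1\to K_2$ send $\alpha_1$ to $\alpha_2$. We decompose $f'(\alpha_1)$ and express $\gamma$ through the quotients $\gamma_j/\iota(\gamma_j)$. Here $|\operatorname{disc}K_1|\le\frd$. If they are not conjugate, we decompose both $f'(\alpha_1)$ and $f'(\alpha_2)$. Here $|\operatorname{disc}K_1\operatorname{disc}K_2|\le\frd$.

In either case Proposition \ref{P:Baker} gives $\log x\ll\frd^{1/2+2\epsilon}\log\log x$, and the result follows.
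\end{proof}

\section{Proof of Theorems \ref{Th:powers} and \ref{Th:forms}}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{Th:powers}]
Let $k=y^m-x^n$ with $0<|k|\le N$. Either $|x|^n\le N$, or $x$ and $y$ are nonzero and $|y|^m-|x|^n=\pm k$.

Under (C1), Proposition \ref{P:size} (a), applied to suitable powers of $|x|$ and $|y|$, shows that $\calR(N)=\calR(N,\Lambda)$ for some $\Lambda\ll N^{1/2+\epsilon}$. Since $6/(mn)+7/16<\vartheta$, Theorem \ref{Th:main} gives (a).

Under (C2), Proposition \ref{P:size} (b) with $q=5$ allows $\Lambda\ll N^{1+\epsilon}$. When $mn\ge50$ we have $6/(mn)+7/8\le199/200$. The only pair with $mn<50$ satisfying \eqref{Eq:mn} and (C2) is $(2,15)$, and it satisfies (C1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:forms}]
Put $n=\nu-1$. Each of the six forms is the form of weight $12$ multiplied by a monomial in the Eisenstein series $E_4$ and $E_6$, which are congruent to $1$ modulo $2$. Hence $\tau_\nu(r)\equiv\tau(r)\bmod 2$, and this is odd only when $r$ is an odd square.

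For a prime $p$, let $\alpha,\bar\alpha$ be the roots of $T^2-\tau_\nu(p)T+p^n$. They are complex conjugates by Deligne's bound $|\tau_\nu(p)|\le2p^{n/2}$. For odd $d\ge3$ put
$$
\Phi_{d,p}=\prod_{\substack{1\le j<d\\ \gcd(j,d)=1}}\bigl(\alpha-\rme^{2\pi\sqrt{-1}j/d}\bar\alpha\bigr)
=\prod_{\substack{1\le j<d/2\\ \gcd(j,d)=1}}\Bigl(\tau_\nu(p)^2-4p^n\cos^2\frac{\pi j}d\Bigr)\in\Z .
$$
For odd $e$, the Hecke relations give $\tau_\nu(p^{e-1})=\prod_{d\mid e,\,d>1}\Phi_{d,p}$. Let $\mathcal A$ be the set of integers $\ge2$ of the form $|\Phi_{d,p}|$. By multiplicativity, every odd value of $|\tau_\nu|$ is a product of elements of $\mathcal A$.

We first count the elements of $\mathcal A\cap[2,N]$ with $d\ge7$. For prime values this was done in \cite{X}. Large degrees are controlled by linear forms in logarithms, as in \cite{Sc} and, for families of binomial forms, in \cite{FW}.

Let $\gamma=\alpha/\bar\alpha$, so that $\rmh(\gamma)\ll\log p$. If $\gamma$ is not a root of unity, Proposition \ref{P:Baker} gives $\bigl|\log|\gamma^e-1|\bigr|\ll(\log p)(\log d)$ for each $e\mid d$. By M\"obius inversion,
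$$
\log|\Phi_{d,p}|=\Bigl(\frac n2\varphi(d)+O\bigl(\sqrt d\log d\bigr)\Bigr)\log p .
$$
If $\gamma$ is a root of unity, its order is at most $6$. The value at $\gamma$ of the $d$--th cyclotomic polynomial is then a nonzero integer of an imaginary quadratic field, and has modulus $\ge1$. In both cases $|\Phi_{d,p}|\ge p^{\varphi(d)}$ for $d\ge d_0$, with $d_0\geq 7$ independent of $p$. So the indices $d\ge d_0$ contribute $O(N^{1/2})$ elements.

For $7\le d<d_0$, the integer $\Phi_{d,p}$ is a value of a fixed irreducible binary form of degree $\varphi(d)/2\ge3$. By Mahler's theorem \cite{Ma}, such a form takes $O(N^{2/3})$ values in $[-N,N]$.

There remain $d=3$ and $d=5$, for which
$$
\Phi_{3,p}=\tau_\nu(p)^2-p^n,\qquad
4\,\Phi_{5,p}=\bigl(2\tau_\nu(p)^2-3p^n\bigr)^2-5\,(p^2)^n .
$$
These are values of $y^2-x^n$ and of $y^2-5x^n$. The pairs $(2,15)$ and $(2,21)$ satisfy (C1), with $\vartheta=4/5$ and $\vartheta=5/7$, and the pair $(2,25)$ satisfies (C2). For $\nu\in\{16,22,26\}$, Theorem \ref{Th:powers} therefore gives $\sharp(\mathcal A\cap[2,N])=O(N^{\vartheta_\nu+\epsilon})$.

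It follows that $\prod_{c\in\mathcal A}(1-c^{-s})^{-1}$ converges for every $s>\vartheta_\nu$. So at most $O(N^s)$ integers up to $N$ are products of elements of $\mathcal A$. This proves (a).

In (b), an odd prime $\ell=|\tau_\nu(r)|$ is equal to some $|\Phi_{d,p}|$ with $p\mid r$. The indices $d\ge7$ have been treated above. For $d=3$ and $d=5$ we apply Theorem \ref{Th:main} with $\Lambda=2N^{4/5}$, and note that $6/(2n)+7/10\le107/110$.
\end{proof}

\section{Conjectures}\label{S:conj}

Conditions (C1) and (C2) were used only to bound $x$. The $abc$ Conjecture implies that $|x|$ is bounded by a power of $|y^m-x^n|$. A far weaker statement would be enough.

\begin{conjecture}\label{Conj}
Assume \eqref{Eq:mn}. If $x,y$ are positive integers and $k=y^m-x^n\ne0$, then $\log x\ll|k|^{4/5}$.
\end{conjecture}

\begin{theorem}
If Conjecture \ref{Conj} holds for the pair $(m,n)$, then $\sharp\calR(N)=O(N^{107/110+\epsilon})$. If it holds for the pair $(2,\nu-1)$, the same bound holds for the number of odd values of $\tau_\nu$ in $[-N,N]$.
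\end{theorem}

\begin{proof}
For the first assertion, apply Theorem \ref{Th:main} with $\Lambda\ll N^{4/5}$ and $mn\ge22$. The second follows from the first as in the proof of Theorem \ref{Th:forms} (a).
\end{proof}

For Ramanujan's function the relevant pair is $(2,11)$. There Proposition \ref{P:size} (b) gives the exponent $5/2+\epsilon$, whereas Theorem \ref{Th:main} requires an exponent smaller than $64/77$.

\end{document}
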